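\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
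\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\title[Simple zeros of Hecke $L$-functions]{Simple zeros of Hecke $L$-functions of prime conductor on algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Fix a curve over a finite field $\Fq$. We prove that, for every prime of large degree $d$, all but a proportion $o(1)$ of the Hecke characters with that conductor have complex $L$-functions with only simple zeros. The conclusion holds for each character whose order on inertia is at least $q^d/d^{1-\varepsilon}$. There is no restriction on $q$ or on the curve, and no average over the conductor. We also bound the number of distinct zeros of every tame character from below. The bound shows that every Dirichlet character of maximal order modulo a prime of $\Fq[\theta]$ has simple zeros. The proofs use the rank-one shtukas underlying multivariate Pellarin series to make a Hasse--Witt operator cyclic.
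\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Relation to earlier work}

Pellarin's series \cite{Pellarin} and their multivariate forms $\sum_f f(t_1)\cdots f(t_s)f^{-n}$ interpolate Dirichlet $L$-values in characteristic $p$. Hu, Yau, and Yu \cite{HYY} recently established generating identities for such values on arbitrary curves, with coefficients expressed through rank-one shtukas. When the variables are specialized to points over a finite field, series of this kind become reductions of complex $L$-functions. That connection goes back to Goss and Sinnott \cite{GS}. It has been applied to class groups and $p$-ranks of cyclotomic function fields \cite{Angles,BT}. Here we apply it to the complex zeros.

The zeros of a primitive $L$-function are expected to be simple, apart from rare exceptions. Analytic methods give a positive proportion. Assuming the Riemann hypothesis, Montgomery obtained $2/3$ for the Riemann zeta function \cite{Montgomery}. Assuming its generalization, Chandee, Lee, Liu, and Radziwi\l\l\ obtained $11/12$ for Dirichlet $L$-functions on average over the modulus \cite{CLLR}. Hua and Yang give an unconditional proportion for a single prime modulus \cite{HY}.

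Over function fields, monodromy methods give much more when $q\to\infty$ \cite{KS,Kowalski}. For fixed $q$, the low-lying zeros of characters to a prime modulus were studied in \cite{AMPT}, and Bui and Florea recovered Montgomery's proportion for quadratic characters \cite{BF}. The density-one theorem of Koymans, Pagano, and Shusterman \cite{KPS} concerns the central values of quadratic characters.

Two earlier ideas enter our proofs. Angl\`es observed that semisimplicity of Frobenius converts cyclicity of a class group component into simplicity of zeros \cite[Proposition 4.3 of the preprint]{Angles}. We apply that principle to coherent cohomology. We also use Raynaud's theta divisor \cite{Raynaud}, whose application to tame covers through the digits of their local exponents is due to Tamagawa \cite{Tamagawa}. For related results on covers with generic branch points, see \cite{Blache}.

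\subsection{The motivating question}

Let $\mathcal X/\Fq$ be a smooth, projective, geometrically connected curve of genus $g$, with function field $K$ of characteristic $p$. A \emph{Hecke character} means a finite-order complex character $\chi$ of the id\`ele class group of $K$. If its conductor $\mathfrak f$ is nontrivial, then
\[
 L(u,\chi):=\prod_{v\nmid\mathfrak f}\bigl(1-\chi(v)u^{\deg v}\bigr)^{-1}
\]
is a polynomial of degree $2g-2+\deg\mathfrak f$. Twisting $\chi$ by a character of the degree rescales $u$, so we count characters up to these \emph{constant twists}.

Keep $\mathcal X$ and $q$ fixed. Given a prime $\fp$ of large degree, does $L(u,\chi)$ have only simple zeros for almost every $\chi$ of conductor $\fp$? We show that it does, and that the order of $\chi$ gives a sufficient condition.

\subsection{A lower bound for every tame character}

\begin{theoremletter}\label{thm:A}
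\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\chi$ have squarefree conductor, and let $N$ be its order on the inertia group at some prime. If $N>1+q+\cdots+q^r$, then $L(u,\chi)$ has at least $r$ distinct zeros.
\item Let $P\in\Fq[\theta]$ be irreducible of degree $d\geqslant2$. If $\chi$ is a Dirichlet character modulo $P$ of order at least $(q^d-1)/(q-1)$, then every zero of $L(u,\chi)$ is simple.
\end{enumerate}
\end{theoremletter}

Part (i) gives at least $\lfloor\log_qN\rfloor-1$ distinct zeros. Hence a proportion $1-o(1)$ of the zeros are simple for every Dirichlet character modulo $P$ of order $q^{d-o(d)}$.

\subsection{Simplicity over an arbitrary curve}

\begin{definition}
Put $Q_d:=(q^d-1)/(q-1)$. If the conductor of $\chi$ is a prime of degree $d$, then the order $N$ of $\chi$ on inertia divides $Q_d$. The \emph{index} of $\chi$ is $Q_d/N$.
\end{definition}

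\begin{theoremletter}\label{thm:B}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $\varepsilon>0$ there is $d_0=d_0(\mathcal X,\varepsilon)$ with the following property. If the conductor of $\chi$ is a prime of degree $d\geqslant d_0$ and the index of $\chi$ is at most $d^{1-\varepsilon}$, then every zero of $L(u,\chi)$ is simple.
\item Fix $0<\eta<1/2$. Outside a set of at most $q^{(2\eta+o(1))d}$ primes of degree $d$, the same conclusion holds for all characters of index at most $q^{\eta d}$.
\end{enumerate}
\end{theoremletter}

\begin{theoremletter}\label{thm:C}
Let $\fp$ be any prime of sufficiently large degree $d$. The proportion of Hecke characters of conductor $\fp$ for which $L(u,\chi)$ has a multiple zero is at most $(\log\log d)^{O(1)}/\log d$.
\end{theoremletter}

Implied constants depend only on $\mathcal X$ and, where they occur, on $\varepsilon$ and $\eta$. On the projective line, the characters of conductor $P$ are the nontrivial even Dirichlet characters. Odd characters also ramify at infinity, and for them we prove only Theorem~\ref{thm:A}.

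\subsection{Organization of the paper}

Section~\ref{sec:prelim} bounds the number of distinct zeros by the degree of a minimal polynomial in characteristic $p$ and proves Theorem~\ref{thm:A}. Section~\ref{sec:clusters} treats a special Galois conjugate of $\chi$. Over $\Fq[\theta]$, its Dirichlet series reduces to
\[
 \sum_{f\ \mathrm{monic},\ P\nmid f}\frac{f(y)^a}{f(x)^a}\,u^{\deg f},
\]
a multicharacter Pellarin series of weight $a$ at two roots $x,y$ of $P$. The required cyclicity becomes an algebraic condition on $(x,y)$ that does not involve $d$. Section~\ref{sec:divisor} shows that this condition holds outside a curve of small degree. Section~\ref{sec:count} avoids that curve and proves Theorems~\ref{thm:B} and~\ref{thm:C}. Section~\ref{sec:examples} contains two examples.

\section{Preliminaries on tame characters and Hasse--Witt operators}\label{sec:prelim}

\subsection{Covers and eigensheaves}

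\begin{notation}
Let $k$ be an algebraic closure of $\Fq$, let $X:=\mathcal X_k$, and let $\sigma:X\to X$ be the $q$-Frobenius morphism over $k$. For a point $x$, write $x_j:=\sigma^j(x)$. Then $\sigma^*x_{j+1}=qx_j$ as divisors. Fix a homomorphism $\overline{\mathbb Z}\to k$, denoted by a bar. An algebraic integer is called a \emph{unit at $p$} if its image is nonzero.
\end{notation}

In this section, $\chi$ has nontrivial squarefree conductor. Constant twists and Galois conjugation preserve the multiplicities of the zeros. After a constant twist, we assume that $\chi$ is trivial on an id\`ele of degree one. It is then a faithful character of the group $G$ of a geometrically connected cyclic cover of $\mathcal X$. Let $Y\to X$ be the base change of this cover to $k$, and write $\sigma$ also for its Frobenius. We normalize reciprocity so that, for a prime $\ell\ne p$,
\begin{equation}\label{eq:weil}
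 L(u,\chi)=\det\bigl(1-u\sigma^*\mid H^1(Y,\overline{\mathbb Q}_\ell)^\chi\bigr).
\end{equation}

Write $G=G_0\times G_p$, where $G_p$ is the Sylow $p$-subgroup. The conductor is squarefree, so $Y\to Y_0:=Y/G_p$ is \'etale and $\bar\chi$ is a nontrivial faithful character of $G_0$.

\begin{notation}
Let $\cF_\chi$ be the $\bar\chi$-eigensheaf in the direct image of $\cO_{Y_0}$ on $X$. It is a line bundle. Frobenius gives a map $\sigma^*\cF_\chi\to\cF_\chi$, and hence a $k$-linear operator $\tau$ on
\[
 H_\chi:=H^1(X,\cF_\chi)=H^1(Y_0,\cO_{Y_0})^{\bar\chi}.
\]
\end{notation}

\begin{proposition}\label{prop:transfer}
Put $\mu(T):=\prod_\beta(T-\beta)$, where $\beta$ runs over the distinct reciprocal zeros of $L(u,\chi)$. Then $\bar\mu(\tau)=0$ on $H_\chi$.

In particular, if $\tau$ is bijective and has a cyclic vector, then at least $\dim H_\chi$ distinct reciprocal zeros are units at $p$.
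\end{proposition}

\begin{proof}
Frobenius acts semisimply on $H^1(Y,\overline{\mathbb Q}_\ell)$. Moreover, $\End(\Pic^0Y)$ is torsion-free, and $\End(\Pic^0Y)\otimes\overline{\mathbb Q}_\ell$ acts faithfully on that space; see \cite{Tate}. By \eqref{eq:weil}, it follows that
\[
 \mu(\sigma^*)\sum_{\gamma\in G}\chi(\gamma)^{-1}\gamma^*=0
 \quad\text{in }\End(\Pic^0Y)\otimes\overline{\mathbb Z}.
\]
Apply this identity to the tangent space $H^1(Y,\cO_Y)$ of $\Pic^0Y$. If $f:Y\to Y_0$ is the quotient map, the sum acts as $|G_0|\,f^*e_{\bar\chi}\Tr_f$, where $e_{\bar\chi}$ is the projector onto $H_\chi$.

Since $f$ is \'etale, $\Tr_f:f_*\cO_Y\to\cO_{Y_0}$ is surjective, and so it is surjective on $H^1$. By the Hochschild--Serre sequence, the kernel of $f^*$ on $H^1(Y_0,\cO_{Y_0})$ is $H^1(G_p,k)$, on which $G_0$ acts trivially. Thus $f^*$ is injective on $H_\chi$, and $\bar\mu(\tau)=0$.

If $\tau$ is bijective and has a cyclic vector, its minimal polynomial has degree $\dim H_\chi$ and nonzero constant term. This polynomial divides $\bar\mu$, which gives the last assertion.
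\end{proof}

\subsection{Local exponents and principal parts}

\begin{notation}
For $x\in X(k)$, let $\alpha_x\in[0,1)$ be the order of a local generator of $\cF_\chi$ at a point of $Y_0$ above $x$, divided by the ramification index. Let $\delta_x\in H_\chi$ be the class of a principal part of $\cF_\chi$ having a simple pole at $x$.
\end{notation}

\begin{lemma}\label{lem:local}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The exact denominator of $\alpha_x$ is the order $N$ of $\chi$ on inertia at $x$. After a Galois conjugation of $\chi$, it can be made equal to any prescribed fraction in $[0,1)$ with exact denominator $N$.
\item Frobenius induces $\sigma^*\cF_\chi\simeq\cF_\chi(-\sum_xn_xx)$, where
\[
 n_x:=q\alpha_{\sigma(x)}-\alpha_x\in\{0,\ldots,q-1\}.
\]
Moreover, $\deg\cF_\chi=-\sum_x\alpha_x$ and $\dim H_\chi=g-1+\sum_x\alpha_x$.
\item If $x$ lies over a prime of degree $d$, then $(q^d-1)\alpha_x=\sum_{j=0}^{d-1}n_{x_j}q^j$.
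\item If $n_x=q-1$, then $\tau(k\delta_{\sigma(x)})=k\delta_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{(i).} Inertia has order $N$ and acts on the cotangent line by a faithful character $\psi$. The restriction of $\bar\chi$ is $\psi^{N\alpha_x}$, and it is faithful. Replacing $\chi$ by $\chi^c$ multiplies $\alpha_x$ by $c$ modulo $1$. Every unit modulo $N$ lifts to a unit modulo $|G|$.

\emph{(ii).} Frobenius multiplies orders by $q$, which gives the formula for the integer $n_x$. It satisfies $-1<n_x<q$. Taking degrees gives $(q-1)\deg\cF_\chi=-\sum n_x=-(q-1)\sum\alpha_x$. This degree is negative, so Riemann--Roch gives the dimension.

\emph{(iii).} The sum telescopes.

\emph{(iv).} A simple pole at $\sigma(x)$ pulls back to a pole of order $q$ at $x$. The map to $\cF_\chi$ lowers this order by exactly $q-1$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
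\emph{(i).} Let $x$ lie over the given prime, of degree $d$. Since $N\mid q^d-1$, we have $r<d$. Conjugate $\chi$ so that $\alpha_x=1-1/N$. Lemma~\ref{lem:local}(ii) gives
\[
 \alpha_{x_{-i}}=1-q^i/N\quad(0\leqslant i\leqslant r),\qquad
 n_{x_{-i}}=q-1\quad(1\leqslant i\leqslant r).
\]
Therefore
\[
 \deg\cF_\chi(x_0+x_{-1}+\cdots+x_{1-r})
 \leqslant r-\sum_{i=0}^r\Bigl(1-\frac{q^i}N\Bigr)<0.
\]
This bundle has no nonzero section, so $\delta_{x_0},\ldots,\delta_{x_{1-r}}$ are linearly independent. By Lemma~\ref{lem:local}(iv), so are $\delta_x,\tau\delta_x,\ldots,\tau^{r-1}\delta_x$. Proposition~\ref{prop:transfer} now gives $\deg\mu\geqslant r$.

\emph{(ii).} Here $N$ is the order of $\chi$. If $N>Q_d$, part (i) applies with $r=d-1\geqslant\deg L(u,\chi)$. If $N=Q_d$, then $\chi$ is even and $\deg L(u,\chi)=d-2$, and part (i) applies with $r=d-2$.
\end{proof}

\section{Cyclicity through a shtuka with two clusters}\label{sec:clusters}

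\subsection{Regular shtukas}

\begin{notation}\label{not:clusters}
Fix integers $w\geqslant2$ and $b=\sum_{j=0}^{w-1}b_jq^j$, with $0\leqslant b_j<q$, and put $a:=b+1$. For $x,y\in X(k)$, define divisors
\[
 E:=y-x+\sum_{j=0}^{w-1}b_j(y_j-x_j),\qquad
 \Delta:=\sum_{j=0}^{w-1}\bigl((q-1-b_j)x_j+b_jy_j\bigr),
\]
and $S_i:=x_1+\cdots+x_i$. They satisfy
\begin{equation}\label{eq:divisors}
 E+\sigma^*S_w=y+S_{w-1}+\Delta.
\end{equation}
\end{notation}

A \emph{shtuka at $(x,y)$} will mean a line bundle $\cG$ with an isomorphism $\sigma^*\cG\simeq\cG(-E)$. Such a bundle has degree zero. Put
\[
 H_i:=H^1(X,\cG(-S_i)),\qquad H':=H^1(X,\cG(-y-S_{w-1})).
\]
Then $\dim H_w=\dim H'=g+w-1$ and $\dim H_{w-1}=g+w-2$. Since $\Delta$ is effective, \eqref{eq:divisors} shows that Frobenius induces a map
\[
 \tau':H_w\longrightarrow H'.
\]
Let $t:H_w\to H_{w-1}$ be its composite with the natural surjection $H'\to H_{w-1}$. Let $s:H_w\to H_{w-1}$ be the natural surjection.

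\begin{definition}
The shtuka $\cG$ is \emph{regular} if $\tau'$ is bijective and $t-\lambda s$ is surjective for every $\lambda\in k$.
\end{definition}

Rescaling the isomorphism does not affect regularity.

\subsection{Comparison with the Hasse--Witt operator}

\begin{proposition}\label{prop:cyclic}
Let the conductor of $\chi$ be a prime of degree $d$, and let $x$ lie over it. Suppose that
\begin{equation}\label{eq:exponent}
 \alpha_x=\frac{a(q^R-1)}{q^d-1},\qquad w\leqslant R\leqslant d-w.
\end{equation}
Then $\cG:=\cF_\chi(S_R)$ is a shtuka at $(x,x_R)$. If it is regular, then $\tau$ is bijective on $H_\chi$ and has a cyclic vector.
\end{proposition}

\begin{proof}
We have $a(q^R-1)=(q^R-1)-b+bq^R$. Lemma~\ref{lem:local}(iii) therefore gives
\begin{equation}\label{eq:digits}
 n_{x_j}=\begin{cases}
 q-1-b_j,&0\leqslant j<w,\\
 q-1,&w\leqslant j<R,\\
 b_{j-R},&R\leqslant j<R+w,\\
 0,&R+w\leqslant j<d.
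 \end{cases}
\end{equation}
With $y=x_R$, this yields $\sigma^*S_R-\sum_jn_{x_j}x_j=S_R-E$. Hence $\sigma^*\cG\simeq\cG(-E)$.

Write $\delta_j:=\delta_{x_j}$. The natural surjections from $H_\chi=H^1(X,\cG(-S_R))$ onto $H_w$, $H'$, and $H_{w-1}$ have respective kernels
\[
 \langle\delta_{w+1},\ldots,\delta_R\rangle,\qquad
 \langle\delta_w,\ldots,\delta_{R-1}\rangle,\qquad
 \langle\delta_w,\ldots,\delta_R\rangle.
\]
By Lemma~\ref{lem:local}(iv), $\tau$ maps the first kernel onto the second. The induced map on the quotients is $\tau'$. If $\cG$ is regular, then $\tau$ is surjective, and hence bijective.

The same lemma shows that $k[\tau]\delta_R$ contains the third kernel. Suppose that $k[\tau]\delta_R\ne H_\chi$. There is then a nonzero linear form $\phi$ vanishing on $k[\tau]\delta_R$ with $\phi\tau=\lambda\phi$ for some $\lambda\in k$. It factors through $H_{w-1}$ and annihilates the image of $t-\lambda s$. This contradicts regularity.
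\end{proof}

\section{The divisor of irregular shtukas}\label{sec:divisor}

By the \emph{partial degrees} of a divisor on a product of two curves, we mean its intersection numbers with the fibers of the two projections.

\begin{theorem}\label{thm:divisor}
There are integers $w_0\geqslant2$ and $b^*\in q\mathbb Z$, depending only on $\mathcal X$, with the following property. Let $w\geqslant w_0$, $0\leqslant b<q^w$, and $b\equiv b^*\pmod{q^{w_0}}$. Then there is a symmetric effective divisor $\cE_{b,w}\subset X\times X$, with partial degrees $O(w^2q^w)$, such that every shtuka at a point outside $\cE_{b,w}$ is regular.
\end{theorem}

\subsection{The parameter surface and two determinants}

Let $J:=\Pic^0X$. Write $F:=\sigma_*$ for its Frobenius endomorphism and $V:=\sigma^*$, so that $FV=VF=q$. Both $F-1$ and $V-1$ are isogenies. Choose an integer $h\geqslant1$ such that $\gamma:=h(V-1)^{-1}$ is an endomorphism of $J$.

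Fix $o\in X(k)$. Pulling back multiplication by $h$ and normalizing a reduced component gives a smooth, projective, irreducible curve $Z$, a finite map $\pi:Z\to X$, and a map $\rho:Z\to J$ with $h\rho(z)=[\pi(z)-o]$. None of these data depend on $b$ or $w$.

For $(z,z')\in Z^2$, put $x=\pi(z)$ and $y=\pi(z')$. The classes of the shtukas at $(x,y)$ are the solutions of $(V-1)[\cG]=-[E]$. They are
\begin{equation}\label{eq:family}
 [\cG]=T+\gamma\Bigl(1+\sum_{j=0}^{w-1}b_jF^j\Bigr)\bigl(\rho(z)-\rho(z')\bigr),
\end{equation}
where $T$ runs over the finite group $\ker(V-1)(k)$.

Fix $T$. Pull back along \eqref{eq:family} the Poincar\'e bundle that is trivial on $\{o\}\times J$, and call the resulting bundle on $X\times Z^2$ again $\cG$. We let $\sigma$ act only on the factor $X$. The seesaw principle gives a line bundle $\cM$ on $Z^2$ with
\[
 \sigma^*\cG\simeq\cG(-E)\otimes\cM.
\]
The restrictions of $\cG$ and $\sigma^*\cG$ to $\{o\}\times Z^2$ are algebraically equivalent. The map $z\mapsto x_j$ has degree $q^j\deg\pi$. Consequently
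\begin{equation}\label{eq:M}
 \deg\cM|_{Z\times\{z'\}}=-a\deg\pi,\qquad
 \deg\cM|_{\{z\}\times Z}=a\deg\pi.
\end{equation}

The spaces $H_{w-1}$, $H_w$, and $H'$ are the fibers of vector bundles on $Z^2$, which we denote by the same letters. Frobenius gives $\tau':H_w\to H'\otimes\cM$. Put
\[
 \Phi:=\det\tau'.
\]
Let $W:=H_{w-1}^\vee$ and $W^+:=H_w^\vee$, of ranks $r:=g+w-2$ and $r+1$. The transpose of $s$ makes $W$ a subbundle of $W^+$. The transpose of $t$ is a map $t^*:W\to W^+\otimes\cM$. Let $\Psi$ be the determinant of
\begin{equation}\label{eq:Psi}
 \bigoplus_{i=0}^rW\otimes\cM^i\longrightarrow
 \bigoplus_{i=1}^rW^+\otimes\cM^i,\qquad
 (v_i)_i\longmapsto(t^*v_{i-1}-v_i)_i.
\end{equation}
Both sides have rank $r(r+1)$.

If $t-\lambda s$ is not surjective at some point, then $t^*v=\lambda v$ there for some $v\ne0$, and $(\lambda^iv)_i$ lies in the kernel of \eqref{eq:Psi}. Thus $\cG$ is regular wherever $\Phi\Psi\ne0$.

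\subsection{Nonvanishing of the first determinant}

Raynaud's theorem \cite[Th\'eor\`eme 4.1.1]{Raynaud} says that, on any smooth projective curve over $k$, pullback by the relative $p$-Frobenius is bijective on the cohomology of a general line bundle of degree zero. The morphism $\sigma$ is a composite of such Frobenius maps, and each of them induces an isogeny on $\Pic^0$. Hence, for
\[
 \cB:=\sigma_*\cO_X/\cO_X,
\]
the bundle $\cB\otimes\cL$ has no cohomology when $\cL\in J$ is general. Its determinant of cohomology defines an effective divisor $\Theta\subset J$, which is empty if $g=0$.

\begin{lemma}\label{lem:I}
There is a finite set $I$ of positive integers such that, with $F_I:=\sum_{j\in I}F^j$,
\begin{equation}\label{eq:avoid}
 \bigl(1+(F-1)F_I\bigr)[x-y]\notin(V-1)\Theta
\end{equation}
on a nonempty open subset of $X\times X$.
\end{lemma}

\begin{proof}
If $g=0$, take $I=\varnothing$. Otherwise, the map
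\[
 X^{g+1}\longrightarrow J,\qquad
 (P_0,\ldots,P_g)\longmapsto[P_0-o]+(F-1)\sum_{i=1}^g[P_i-o]
\]
is surjective. Near $(o,\ldots,o)$, the inverse image of $(V-1)\Theta$ therefore lies in the zero set of a nonzero regular function. Choose $f\geqslant1$ so that $o$ and a local parameter $\xi$ at $o$ are defined over $\mathbb F_{q^f}$. Expand the function as a power series $\phi(\xi_0,\ldots,\xi_g)$.

There are multiples $0<j_1<\cdots<j_g$ of $f$ such that
\[
 \phi\bigl(\xi,\xi^{q^{j_1}},\ldots,\xi^{q^{j_g}}\bigr)\ne0.
\]
Indeed, divide $\phi$ by the largest possible power of $\xi_g$, set $\xi_g=0$, and choose $j_1,\ldots,j_{g-1}$ by induction. Every sufficiently large $j_g$ then works.

Take $I=\{j_1,\ldots,j_g\}$. The open condition \eqref{eq:avoid} holds for $y=o$ and general $x$.
\end{proof}

From now on, put $b^*:=(q-1)\sum_{j\in I}q^j$. This is a multiple of $q$.

\begin{proposition}\label{prop:Phi}
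There is $w_0\geqslant2$ such that $\Phi\ne0$ for every $T$ whenever $w\geqslant w_0$ and $b\equiv b^*\pmod{q^{w_0}}$.
\end{proposition}

\begin{proof}
Let $\cA$ be a line bundle of degree $-w$ and $D$ an effective divisor of degree $(q-1)w$. Frobenius gives a map $H^1(X,\cA)\to H^1(X,(\sigma^*\cA)(D))$ between spaces of the same dimension. Its determinant defines a closed subscheme
\[
 \mathfrak Z\subset\Pic^{-w}X\times\Sym^{(q-1)w}X.
\]
By \eqref{eq:divisors}, the zero scheme of $\Phi$ is the inverse image of $\mathfrak Z$ under the morphism
\[
 f_b:(z,z')\longmapsto\bigl(\cG(-S_w),\Delta\bigr).
\]

\emph{The case $b=b^*$.} Suppose that $w$ exceeds every element of $I$. Then $\Delta=(q-1)\Sigma$, where
\[
 \Sigma:=\sum_{j\in I}y_j+\sum_{0\leqslant j<w,\ j\notin I}x_j.
\]
Put $\cA:=\cG(-S_w)$ and
\[
 \cL:=\cA(\sigma_*\Sigma)=\cG\Bigl(\sum_{j\in I}(y_{j+1}-x_{j+1})\Bigr).
\]
Then $(\sigma^*\cA)(\Delta)=(\sigma^*\cL)(-\Sigma)$.

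Work on the open subset of $Z^2$ where the $w$ points of $\Sigma$ are distinct. There the map $\cL|_{\sigma_*\Sigma}\to\sigma_*(\sigma^*\cL|_\Sigma)$ is an isomorphism. The snake lemma gives an exact sequence of families
\[
 0\longrightarrow\cA\longrightarrow\sigma_*\bigl((\sigma^*\cA)(\Delta)\bigr)
 \longrightarrow\cB\otimes\cL\longrightarrow0.
\]
The two-term complex $\tau'$ thus computes the cohomology of $\cB\otimes\cL$. On this open set, the zero scheme of $\Phi$ is the inverse image of $\Theta$ under $[\cL]$. Also,
\[
 (V-1)[\cL]=\bigl(1+(q-1)F_I-(q-F)F_I\bigr)[x-y]
 =\bigl(1+(F-1)F_I\bigr)[x-y].
\]

For fixed $z'$ and $T$, the map $z\mapsto[\cL]$ is a translate of one fixed morphism $Z\to J$. The degree $\nu$ of the pullback of $\cO_J(\Theta)$ is therefore independent of $z'$, $T$, and $w$. By Lemma~\ref{lem:I}, the image of this map is not contained in $\Theta$ for all but finitely many $z'$. Choose such a $z'$ for which $y_0,\ldots,y_{w-1}$ are distinct. The restriction of $\Phi$ to $Z\times\{z'\}$ then vanishes at $z=z'$ to order at most $\nu$.

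\emph{The general case.} Choose $w_0\geqslant2$ larger than every element of $I$, with $q^{w_0}>\nu$. Let $w\geqslant w_0$ and $b\equiv b^*\pmod{q^{w_0}}$, and take $z'$ as above. Let $Z_0\subset Z$ be the subscheme of length $q^{w_0}$ supported at $z'$.

For $j\geqslant w_0$, the morphisms $\sigma^j\pi$ and $F^j\rho$ are constant on $Z_0$, because $\sigma^j$ and $F^j$ are $q^j$-Frobenius morphisms. On $Z_0\times\{z'\}$ we therefore have $x_j=y_j$ and $F^j(\rho(z)-\rho(z'))=0$. The digits $b_j$ with $j\geqslant w_0$ affect neither $\Delta$ nor \eqref{eq:family} there, so $f_b=f_{b^*}$ on this subscheme. The zero scheme of $\Phi$ meets it in length at most $\nu<q^{w_0}$. Hence $\Phi\ne0$.
\end{proof}

\subsection{Nonvanishing of the second determinant}

\begin{proposition}\label{prop:Psi}
If $\Phi\ne0$, then $\Psi\ne0$.
\end{proposition}

\begin{proof}
Restrict to a curve $Z\times\{z'\}$ on which $\Phi$ is not identically zero, and suppose that $\Psi$ vanishes on it. Trivialize $\cM$ at the generic point. A nonzero element of the kernel of \eqref{eq:Psi} gives a vector $v\ne0$ such that $v,t^*v,\ldots,(t^*)^rv$ all lie in the generic fiber of $W$. These $r+1$ vectors are dependent, so they span a nonzero $t^*$-stable subspace.

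Let $\mathcal S\subset W$ be the corresponding subbundle, of rank $n\geqslant1$. It is saturated in $W^+$, so $t^*$ restricts to a map $\mathcal S\to\mathcal S\otimes\cM$. Its determinant is a section of $\cM^n$, which has negative degree by \eqref{eq:M}. The determinant is therefore zero, and $t^*$ is not generically injective. But $t$ is surjective wherever $\Phi\ne0$, a contradiction.
\end{proof}

\subsection{Degree bounds}

\begin{lemma}\label{lem:degree}
The sections $\Phi$ and $\Psi$ belong to line bundles on $Z^2$ with partial degrees $O(w^2q^w)$.
\end{lemma}

\begin{proof}
Restrict to a fiber of either projection $Z^2\to Z$. A line bundle $\mathcal P$ on $X\times Z$ has a degree $d_1$ on the fibers $X\times\{z\}$, a degree $d_2$ on the fibers $\{x\}\times Z$, and an associated homomorphism $\phi:\Pic^0Z\to J$. Its self-intersection is
\[
 2d_1d_2-\|\phi\|^2,\qquad \|\phi\|^2:=\Tr(\phi^\dagger\phi),
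\]
where $\dagger$ is the adjoint for the canonical polarizations. The form $\|\cdot\|^2$ is positive definite, and $\|F\phi\|^2=q\|\phi\|^2$. The intersection of $\mathcal P$ with the canonical class is $O(|d_1|+|d_2|)$.

Take for $\mathcal P$ any of $\cG(-S_{w-1})$, $\cG(-S_w)$, and $\cG(-y-S_{w-1})$. Then $|d_1|\leqslant w$ and $d_2=O(q^w)$. By \eqref{eq:family}, we have $\phi=\sum_{j=0}^wF^j\phi_j$, with the $\phi_j$ in a fixed finite set. Thus $\|\phi\|^2=O(q^w)$. Riemann--Roch on $X\times Z$ shows that the Euler characteristic of $\mathcal P$ is $O(wq^w)$.

The direct image of $\mathcal P$ on $Z$ is zero, and its first higher direct image has rank $O(w)$. The Leray sequence and Riemann--Roch on $Z$ show that $H_{w-1}$, $H_w$, and $H'$ have degree $O(wq^w)$. Finally, $\Phi$ and $\Psi$ are sections of
\[
 \det H'\otimes(\det H_w)^{-1}\otimes\cM^{r+1}
 \quad\text{and}\quad
 (\det W^+)^r\otimes(\det W)^{-r-1}\otimes\cM^{r(r+1)/2}.
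\]
Since $r=O(w)$ and $a\leqslant q^w$, the bound follows from \eqref{eq:M}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisor}]
By Propositions~\ref{prop:Phi} and~\ref{prop:Psi}, the section $\Phi\Psi$ is nonzero for each $T$. Push its divisor forward by $\pi\times\pi$, sum over $T$, and add the transpose of the result. Lemma~\ref{lem:degree} bounds the partial degrees. By \eqref{eq:family}, every shtuka at a point outside this divisor is regular.
\end{proof}

\section{Simple zeros and the density theorem}\label{sec:count}

\subsection{A criterion for simplicity}

\begin{proposition}\label{prop:criterion}
Let $\fp$ be a prime of degree $d$. Take $b,w$ as in Theorem~\ref{thm:divisor}, and put $m:=\gcd(b+1,Q_d)$. Suppose that there are a point $x$ over $\fp$ and an integer $R$ with
\[
 \gcd(R,d)=1,\qquad w\leqslant R\leqslant d-w,\qquad (x,x_R)\notin\cE_{b,w}.
\]
Then $L(u,\chi)$ has only simple zeros for every $\chi$ of conductor $\fp$ and index $m$.
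\end{proposition}

\begin{proof}
Since $\gcd(Q_R,Q_d)=1$, the fraction $aQ_R/Q_d$ has exact denominator $Q_d/m$. By Lemma~\ref{lem:local}(i), we may conjugate $\chi$ so that \eqref{eq:exponent} holds.

Passing to $\chi^{-1}$ replaces $\alpha_{x_j}$ by $1-\alpha_{x_j}$ and $n_{x_j}$ by $q-1-n_{x_j}$. Reading \eqref{eq:digits} cyclically from the position $R$ shows that $\chi^{-1}$ also satisfies \eqref{eq:exponent}, with $x_R$ and $d-R$ in place of $x$ and $R$. Its shtuka lies at $(x_R,x)$, which is outside $\cE_{b,w}$ by symmetry.

Propositions~\ref{prop:cyclic} and~\ref{prop:transfer} therefore apply to both characters. The polynomial $L(u,\chi)$ has at least $\dim H_\chi$ distinct reciprocal zeros that are units at $p$. Likewise, $L(u,\chi^{-1})$ has at least $\dim H_{\chi^{-1}}$ of them. By the functional equation, $\beta\mapsto q/\beta$ sends the latter to reciprocal zeros of $L(u,\chi)$ that are not units at $p$. The number of distinct zeros of $L(u,\chi)$ is thus at least
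\[
 \dim H_\chi+\dim H_{\chi^{-1}}
 =2g-2+\sum_{j=0}^{d-1}\alpha_{x_j}+\sum_{j=0}^{d-1}(1-\alpha_{x_j})
 =2g-2+d.
\]
This is its degree.
\end{proof}

\subsection{Choice of the Galois conjugate}

\begin{lemma}\label{lem:multiplier}
Fix $\kappa>0$, and let $d$ be sufficiently large. For every divisor $m$ of $Q_d$, there are $b,w$ as in Theorem~\ref{thm:divisor} with $\gcd(b+1,Q_d)=m$ and $q^w=O(md^\kappa)$.
\end{lemma}

\begin{proof}
Put $B:=d^\kappa$. If a prime $\ell$ divides $Q_d$, then the order $j$ of $q$ modulo $\ell$ divides $d$. The primes of order $j$ divide $q^j-1$ and are congruent to $1$ modulo $j$. The number of them up to $B$ is at most
\[
 \min(j\log_2q,\ B/j)\leqslant\sqrt{B\log_2q}.
\]
Since $d$ has $d^{o(1)}$ divisors, at most $B^{1/2+o(1)}$ primes up to $B$ divide $Q_d$.

Both $m$ and $b^*+1$ are prime to $q$. The prime number theorem for the fixed modulus $q^{w_0}$ gives a prime $c\leqslant B$ with $c\nmid Q_d$ and $mc\equiv b^*+1\pmod{q^{w_0}}$. Take $b=mc-1$ and the least $w\geqslant w_0$ with $q^w\geqslant mc$.
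\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
\emph{(i).} Let $m\leqslant d^{1-\varepsilon}$ be the index. Apply Lemma~\ref{lem:multiplier} with $\kappa=\varepsilon/2$. The partial degrees of $\cE_{b,w}$ are then bounded by some
\[
 e=O\bigl(d^{1-\varepsilon/2}\log^2d\bigr).
\]
Consider the $d^2$ pairs of points over the conductor. At most $e$ fibers $\{x\}\times X$ lie in $\cE_{b,w}$, and each remaining fiber meets it in at most $e$ points. So it contains at most $2ed$ of these pairs.

On the other hand, at least $d(\varphi(d)-2w)$ pairs have the form $(x,x_R)$ with $\gcd(R,d)=1$ and $w\leqslant R\leqslant d-w$, where $\varphi$ is Euler's function. Since $\varphi(d)=d^{1-o(1)}$, one of them lies outside $\cE_{b,w}$ when $d$ is large. Proposition~\ref{prop:criterion} applies.

\emph{(ii).} By the prime number theorem, we can choose a prime $R\nmid d$ with $\eta d+\sqrt d\leqslant R\leqslant\eta d+o(d)$. Let $m\leqslant q^{\eta d}$ divide $Q_d$, and apply Lemma~\ref{lem:multiplier} with $\kappa=1$. Then $w\leqslant\eta d+O(\log d)$, so $w\leqslant R\leqslant d-w$ for large $d$.

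Fix a nonconstant function $\theta\in K$. Away from its poles, $\cE_{b,w}$ lies in the zero set of $A(\theta(x),\theta(y))$, for a nonzero polynomial $A$ of degree $O(w^2q^w)$ in each variable. This degree is less than $q^R$, so $A(T,T^{q^R})\ne0$. Hence $(x,x_R)\in\cE_{b,w}$ for only $O(w^2q^{w+R})\leqslant q^{(2\eta+o(1))d}$ points $x$.

The integer $Q_d$ has $q^{o(d)}$ divisors. Discard the primes below these points for all the divisors $m$ in question, and apply Proposition~\ref{prop:criterion} to the remaining primes.
\end{proof}

\subsection{The distribution of the index}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Up to constant twists, the characters of conductor dividing $\fp$ form a finite group. Restriction to inertia maps it onto the dual of $(\cO_\fp/\fp)^\times/\Fq^\times$, a cyclic group of order $Q_d$. The index of a character of conductor $\fp$ is therefore distributed as $\gcd(n,Q_d)$, for $n$ uniform in $\{1,\ldots,Q_d-1\}$. The mean of its logarithm is at most
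\[
 \sum_{\ell\mid Q_d}\frac{\log\ell}{\ell-1}
 \leqslant\sum_{j\mid d}\ \sum_{1\leqslant i\leqslant j\log_2q}\frac{\log(ij+1)}{ij}
 \ll\sum_{j\mid d}\frac{\log^2(2j)}j.
\]
Here the primes $\ell$ are grouped by the order of $q$, as in Lemma~\ref{lem:multiplier}.

Put $\kappa:=1/\log\log d$. The last sum is
\[
 \ll\kappa^{-2}\sum_{j\mid d}j^{\kappa-1}
 \leqslant\kappa^{-2}\prod_{\ell\mid d}\bigl(1-\ell^{\kappa-1}\bigr)^{-1}.
\]
The primes $\ell\leqslant\log d$ contribute $O(\log\log\log d)$ to $\sum_{\ell\mid d}\ell^{\kappa-1}$. There are at most $\log d$ larger prime factors, and each contributes $O(1/\log d)$. Thus the mean of the logarithm of the index is at most $(\log\log d)^{O(1)}$.

By Markov's inequality, the index exceeds $\sqrt d$ for a proportion at most $(\log\log d)^{O(1)}/\log d$ of the characters. Theorem~\ref{thm:B}(i) applies to all the others.
\end{proof}

\section{Examples}\label{sec:examples}

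\begin{example}
Multiple zeros do occur. For odd $q$, the quadratic character of $\Fq(\theta,\sqrt{\theta^q-\theta})$ has reciprocal zeros given by quadratic Gauss sums, and
\[
 L(u,\chi)=\bigl(1-(-1)^{(q-1)/2}qu^2\bigr)^{(q-1)/2}.
\]
Its inertia groups have order two, so Theorem~\ref{thm:A} imposes no condition.
\end{example}

\begin{example}
The reduction used in our proofs need not have simple zeros. Take $q=13$ and $P=\theta^3-2$, and let $x$ be a root of $P$, so that $x^{13}=3x$. Let $\chi$ be the character modulo $P$ that reduces to $f\mapsto f(x)^{-1}$. Carlitz's formula
\[
 \sum_{f\ \mathrm{monic},\ \deg f=i}\frac1f=\prod_{j=1}^i\frac1{\theta-\theta^{q^j}}
\]
shows that $L(u,\chi)$ reduces to
\[
 1-\frac u{2x}+\frac{u^2}{16x^2}=\Bigl(1-\frac u{4x}\Bigr)^2.
\]
The two complex zeros are nevertheless distinct, by Theorem~\ref{thm:A}(ii). This is why Proposition~\ref{prop:transfer} uses the minimal polynomial of $\tau$ rather than its characteristic polynomial.
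\end{example}

\end{document}
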